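\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alemma}{Lemma}[section]
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\dl}{\mathrm{def,lin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Finiteness and rigidity for VB-groupoids over convex Lie algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The deformation complex of a non-transitive Lie algebroid is not elliptic, and its cohomology is often infinite dimensional. We introduce a pointwise convexity condition on the covectors conormal to the orbits and prove a sharp finiteness theorem of Andreotti--Grauert type. Under this condition, the first deformation cohomology bounds the number of moduli of VB-algebroids, VB-groupoids, Poisson structures and actions, and its vanishing implies smooth rigidity. The results apply to the projective actions of simple Lie groups other than $SO(n,1)$, and of their cocompact lattices.
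\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Lie algebroids, Lie groupoids and vector bundles over them all possess deformation complexes. These were constructed by Crainic and Moerdijk \cite{CM} and by Crainic, Mestre and Struchiner \cite{CMS}, and studied in the linear case by La Pastina and Vitagliano \cite{LV1,LV2}. With the grading of \cite{LV2}, the first cohomology is the formal tangent space to the moduli space. One would like it to control actual deformations, as it does for compact complex manifolds: it should be finite dimensional, it should bound the number of moduli, and its vanishing should imply rigidity.

Two general mechanisms are known to produce results of this kind. Over a transitive Lie algebroid the complex is elliptic, and over a proper groupoid one can average \cite{CMS,dHF,Ma}. Beyond these cases, Hamilton's criterion for foliations \cite{Ha} takes the existence of tame homotopy operators as a hypothesis, which has been checked in special examples \cite{EN,As}. Fisher \cite{Fi1} proves that infinitesimal rigidity implies local rigidity for isometric actions, and needs a similar hypothesis for other actions.

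Here we describe a third mechanism, which allows singular and non-closed orbits. A Lie algebroid moves the covectors conormal to its orbits. We call it \emph{$p$-convex} if, along this motion, the length of a covector has only critical points with at least $p$ positive directions. This condition involves two derivatives of the anchor and the choice of a Riemannian metric.

\begin{theorem*}
Let $A$ be a $p$-convex Lie algebroid over a closed manifold.
\begin{enumerate}
\item For every representation $E$ and every $k<p$, the space $H^k(A,E)$ is finite dimensional. This range is optimal.
\item Let $p\ge 3$ and let $W$ be any VB-algebroid over $A$. Then $m=\dim H^1_{\dl}(W)$ is finite. Every VB-algebroid structure close to $W$ is smoothly isomorphic to a member of a set of Hausdorff dimension at most $m$. If $m=0$, it is isomorphic to $W$.
\end{enumerate}
\end{theorem*}

We also prove a completeness theorem of Kodaira--Spencer type. Statement (2) includes the deformations of $A$ itself. It holds for Poisson structures as well, and for actions it only requires $p\ge2$. It passes to VB-groupoids through the van Est theorem of \cite{LV2}.

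As an application, let $G$ be a non-compact simple Lie group, not locally isomorphic to $SO(n,1)$, and let $V$ be any representation without fixed vectors. Then the actions of $G$ and of its torsion-free cocompact lattices on $\mathbb P(V)$ have finitely many smooth moduli, and they are locally rigid if they are infinitesimally rigid. The local rigidity theorems of Kanai \cite{Ka} and Katok--Spatzier \cite{KS} for projective actions concern the homogeneous spaces $G/P$. In contrast, $\mathbb P(V)$ usually has a continuum of $G$-orbits.

Several of our tools come from elsewhere. The convexity condition is modelled on Andreotti--Grauert \cite{AG}. The basic estimate follows the weighted identities of H\"ormander \cite{Ho} and Witten \cite{Wi}, with the Sobolev exponent as the large parameter. The passage from finite to infinite regularity follows Kohn \cite{Ko}. That the growth of covectors yields Fredholm properties on Sobolev spaces is familiar from the microlocal study of Anosov flows and actions \cite{FS,DZ,GGHW} and of random diffeomorphisms \cite{DD}. A different notion of $q$-convexity, for elliptic complex Lie algebroids on manifolds with boundary, appears in \cite{vdLD}. To our knowledge, the condition used here and the resulting theorems are new. We do not construct an analytic Kuranishi space, and we do not claim that our isomorphisms depend smoothly on parameters.

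Section \ref{sec:theory} contains the general theory. Subsection \ref{sec:prel} fixes a framework for the deformation problems above, and Subsection \ref{sec:convex} defines convexity. Subsection \ref{sec:basic} proves the basic estimate, from which Subsection \ref{sec:finite} derives the finiteness theorem. Subsection \ref{sec:moduli} treats the non-linear problem, and Subsection \ref{sec:groupoids} translates the results to VB-groupoids. Section \ref{sec:examples} discusses actions of simple Lie groups, logarithmic tangent bundles, and the optimality of the range of degrees. Two standard estimates are recalled in Appendix \ref{sec:app}.

We use the basic theory of Lie algebroids and VB-algebroids, with the conventions of \cite{LV1,LV2}, and the classical pseudodifferential calculus. Throughout, $M$ is a closed manifold.

\section{Deformations over convex Lie algebroids}\label{sec:theory}

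\subsection{Preliminaries}\label{sec:prel}

Let $A\Rightarrow M$ be a Lie algebroid with anchor $\rho$ and differential $d_A$. Let $F=\bigoplus_{j\ge -e}F^j$ be a graded vector bundle of finite rank, and put $V^k=\bigoplus_q\wedge^qA^*\otimes F^{k-q}$. Only forms of degree $q\le k+e$ occur in $V^k$.

\begin{definition}
An \emph{$A$-complex of depth $e$} is a differential $d:\Gamma(V^k)\to\Gamma(V^{k+1})$ such that $d(fu)=d_Af\wedge u+f\,du$ for all $f\in C^\infty(M)$.
\end{definition}

Representations give $A$-complexes of depth $0$. Representations up to homotopy give $A$-complexes too.

Suppose that $L=\Gamma(V)$ is a differential graded Lie algebra with differential $d_0$. We write
\[
\MC=\{Q\in L^1: d_0Q+\tfrac12[Q,Q]=0\},\qquad d_Q=d_0+[Q,-].
\]
Two elements of $\MC$ are \emph{gauge equivalent} if they are joined by a solution of $\dot Q_\sigma=-d_{Q_\sigma}X_\sigma$, for a smooth path $X_\sigma\in L^0$, $\sigma\in[0,1]$.

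\begin{definition}
We call $L$ a \emph{deformation problem of depth $e$ over $A$} if:
\begin{enumerate}
\item the bracket is a differential operator of order at most one in each entry, and $[X,-]$ is a derivation of the vector bundle $V$ for every $X\in L^0$;
\item for $Q\in\MC$, $d_Q$ is an $A_Q$-complex, where $A_Q$ is a Lie algebroid structure on $A$ that depends on $Q$ through an affine differential operator of order at most one, and $A_0=A$.
\end{enumerate}
\end{definition}

\begin{example}[VB-algebroids]\label{ex:VB}
Let $(W\Rightarrow E;A\Rightarrow M)$ be a VB-algebroid with core $\mathcal C$. By \cite{LV1}, $C_{\dl}(W)$ is the Lie algebra of linear vector fields on the graded vector bundle $W[1]_E\to A[1]$. Its Maurer--Cartan elements are the VB-algebroid structures on the double vector bundle $W$, and gauge equivalent structures are isomorphic. After choosing a splitting and connections, $C_{\dl}(W)=\Gamma(V)$ with
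\[
F^{-1}=A\oplus\operatorname{Hom}(E,\mathcal C),\quad F^0=TM\oplus\operatorname{End}E\oplus\operatorname{End}\mathcal C,\quad F^1=\operatorname{Hom}(\mathcal C,E).
\]
By the Leibniz rule for the commutator, this is a deformation problem of depth $1$. For $E=\mathcal C=0$ it is $C_{\mathrm{def}}(A)$.
\end{example}

\begin{example}[Poisson structures]
On a Poisson manifold, the multivector fields $L^k=\Gamma(\wedge^{k+1}TM)$ form a deformation problem of depth $1$ over the cotangent algebroid.
\end{example}

\begin{example}[Actions]\label{ex:actions}
Let a Lie algebroid $A'\Rightarrow M'$ act on a submersion $M\to M'$, with action algebroid $A$. Take for $F=F^0$ the vertical bundle. The bracket of vertical vector fields makes $\Gamma(V)$ a deformation problem of depth $0$. Its Maurer--Cartan elements are the actions of $A'$ on $M\to M'$, and gauge equivalent actions are conjugate. This covers Lie algebra actions and, for $A'=TM'$, flat connections on fiber bundles.
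\end{example}

\subsection{Convex Lie algebroids}\label{sec:convex}

Choose a Riemannian metric on $M$ and set
\[
\Sigma=\{\xi\in T^*M: \xi\ne0,\ \rho^*\xi=0\},\qquad \varphi(\xi)=\log|\xi|.
\]
For $\alpha\in\Gamma(A)$, let $\widehat\alpha$ be the cotangent lift of $\rho(\alpha)$. It is the Hamiltonian vector field of $\ell_\alpha(\xi)=\la\xi,\rho(\alpha)\ra$. We say that $\xi\in\Sigma$ is \emph{critical} if $\widehat\alpha\varphi(\xi)=0$ for all $\alpha$. In this case we put
\[
\operatorname{Hess}_\xi(\alpha,\alpha')=\widehat\alpha\,\widehat{\alpha'}\varphi(\xi).
\]
The vector field $\widehat{f\alpha}-f\widehat\alpha$ is a multiple of $\ell_\alpha$, so it vanishes on $\Sigma$. Moreover $[\widehat\alpha,\widehat{\alpha'}]=\widehat{[\alpha,\alpha']}$. Hence $\operatorname{Hess}_\xi$ is a symmetric bilinear form on a fiber of $A$.

\begin{definition}
The Lie algebroid $A$ is \emph{$p$-convex} if, for some Riemannian metric, $\operatorname{Hess}_\xi$ has at least $p$ positive eigenvalues at every critical $\xi\in\Sigma$.
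\end{definition}

\begin{remark}
A Lie groupoid integrating $A$ acts on $\Sigma$ by the dual of its normal representation. The definition is then a condition on the critical points of the functions $g\mapsto\log|g\cdot\xi|$ on the source fibers. We do not assume that $\Sigma$ is smooth or that the critical points are non-degenerate. If there are no critical covectors, as in the transitive case, then $A$ is $p$-convex for all $p$.
\end{remark}

\subsection{The basic estimate}\label{sec:basic}

In this subsection and the next, $A$ is $p$-convex, $d$ is an $A$-complex of depth $e$, and $k+e<p$.

Choose metrics and metric connections on $A$ and on each $F^j$. Put $\Delta=1+\nabla^*\nabla$, $\Lambda=\Delta^{1/2}$ and $\la u,v\ra_s=\la\Lambda^su,\Lambda^sv\ra_{L^2}$. We write $\mathsf W^s$ for the corresponding Sobolev space, omit the subscript $s=0$, and denote by $\Psi^j$ the pseudodifferential operators of order $j$.

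When $d=d_Q$ comes from a deformation problem, we track the dependence on $Q$ through $N_s=N_s(Q)=1+\|Q\|_s$. For a single complex, read $N_s=1$. The letter $a$ denotes a large even integer that depends only on the problem.

For even $s\geq 2$, Lemma \ref{lem:comm} gives
\begin{equation}\label{eq:ds}
d^{(s)}:=\Lambda^sd\Lambda^{-s}=d+sB+R_s,\qquad B=\tfrac12[\Delta,d]\Delta^{-1}\in\Psi^0,\quad R_s\in\Psi^{-1}.
\end{equation}
Along $\Sigma$, the operator $d+sB$ behaves like the Witten deformation of $d$ by $\varphi$. Put
\[
\mathcal E_s(u)=\|(d+sB)u\|^2+\|(d+sB)^*u\|^2.
\]

\begin{proposition}\label{prop:basic}
There are $c,s_0>0$ such that, for all $s\ge s_0$ and $u\in\Gamma(V^k)$,
\[
cs\|u\|^2\le\mathcal E_s(u)+C_s\|u\|_{-1}^2 .
\]
In a deformation problem, the same constants work for all $d_Q$ with $Q\in\MC$ and $\|Q\|_a$ small enough.
\end{proposition}

\begin{proof}
We complexify all bundles. Constants $C$ without subscript are independent of $s$. Put $\mathcal N(u)=\|u\|+\|\rho^*\nabla u\|$. Call a term \emph{negligible} if it is bounded by $C_s\mathcal N(u)\|u\|_{-1}$, and write $\succeq$ for an inequality up to negligible terms. For instance, $\la Pu,u\ra$ is negligible if $P\in\Psi^{-1}$. So is $\|\rho^*\nabla u\|_{-1}^2$, by interpolation.

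\emph{Step 1: local formulas.} Over a chart, take orthonormal frames of the $F^j$ and an orthonormal frame $\alpha_1,\dots,\alpha_n$ of $A$. Let $\iota_j$ be the contraction with $\alpha_j$, let $\epsilon_j=\iota_j^*$, and let $Y_j$ be the skew-adjoint part of $\rho(\alpha_j)$, acting on components. Up to operators of order zero,
\[
d=\sum\epsilon_jY_j,\qquad [Y_i,Y_j]=\sum c_{ij}^lY_l .
\]
For any scalar operators $D_j$, the relation $\iota_j\epsilon_i+\epsilon_i\iota_j=\delta_{ij}$ shows that $D=\sum\epsilon_jD_j$ satisfies
\begin{equation}\label{eq:bochner}
D^*D+DD^*=\sum_j D_j^*D_j+\sum_{i,j}\epsilon_i\iota_j[D_i,D_j^*].
\end{equation}
Taking $D_j=Y_j$ and using a partition of unity, we get
\begin{equation}\label{eq:N}
\mathcal N(u)^2\le C_s\big(\mathcal E_s(u)+\|u\|^2\big).
\end{equation}

If $P$ is a scalar operator, $[Y_j,P]$ has principal symbol $\widehat\alpha_j\sigma(P)$. Let $\Theta_j\in\Psi^0$ be scalar and self-adjoint, with symbol $\theta_j=\widehat\alpha_j\varphi$. Since $\Delta$ is scalar up to first order terms,
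\begin{equation}\label{eq:B}
B=-\sum\epsilon_j\Theta_j+\sum G_jY_j+G_0,\qquad G_0,G_j\in\Psi^{-1}.
\end{equation}
From now on $D_j=Y_j-s\Theta_j$. Put $H_{ij}=\frac12([Y_i,\Theta_j]+[Y_j,\Theta_i])$. Its symbol equals $\operatorname{Hess}_\xi(\alpha_i,\alpha_j)$ at a critical $\xi$. Direct computation gives
\begin{align}
[D_i,D_j^*]&=-[Y_i,Y_j]-2sH_{ij}+s^2[\Theta_i,\Theta_j],\notag\\
\|D_jv\|^2&=\|Y_jv\|^2+s^2\|\Theta_jv\|^2+s\la H_{jj}v,v\ra,\label{eq:noncrit}\\
\|D_jv\|^2&=\|D_j^*v\|^2+2s\la H_{jj}v,v\ra.\label{eq:crit}
\end{align}
Insert the first line into \eqref{eq:bochner} and write $Y_l=D_l+s\Theta_l$. For $0<\delta\le\frac12$ we obtain
\begin{equation}\label{eq:main}
\begin{aligned}
\|Dv\|^2+\|D^*v\|^2\succeq{}&(1-\delta)\sum\|D_jv\|^2-2s\sum\la\epsilon_i\iota_jH_{ij}v,v\ra\\
&-Cs\sum\|\Theta_lv\|\|v\|-C\delta^{-1}\|v\|^2,
\end{aligned}
\end{equation}
where $C$ depends only on the frame.

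\emph{Step 2: microlocal estimate.} We claim that every unit covector $\xi_0$ has a conic neighborhood $U$ such that, for some $c>0$ and all large $s$,
\begin{equation}\label{eq:micro}
\mathcal E_s(v)\succeq cs\|v\|^2,\qquad v=\psi u,
\end{equation}
whenever $\psi\in\Psi^0$ is scalar, supported in the chart, and has symbol supported in $U$. We use freely that a strict inequality between symbols of order zero on $\overline U$ gives the corresponding inequality between quadratic forms on $v$, up to negligible terms (G\aa rding's inequality).

If $\xi_0\notin\Sigma$, then $\rho^*\nabla$ is elliptic on a small $U$. So $\|v\|^2$ is itself negligible, and there is nothing to prove. Let $\xi_0\in\Sigma$. By \eqref{eq:B},
\[
\mathcal E_s(v)\succeq\tfrac12\big(\|Dv\|^2+\|D^*v\|^2\big)-C\|v\|^2,
\]
so it suffices to bound the right hand side of \eqref{eq:main}.

If $\xi_0$ is not critical, choose $U$ so that $\sum\theta_j^2>\gamma>0$ on $\overline U$. Then \eqref{eq:noncrit} and \eqref{eq:main} give the lower bound $(\gamma s^2/2-Cs)\|v\|^2$.

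If $\xi_0$ is critical, choose the frame so that $\operatorname{Hess}_{\xi_0}$ is diagonal, with eigenvalues $h_j$. Put $h_j^+=\max(h_j,0)$. At least $p$ of the $h_j$ are positive, so
\[
\nu:=\min_{|J|<p}\Big(\sum_jh_j^+-\sum_{j\in J}h_j\Big)>0 .
\]
Given $\delta$, choose $U$ so that $|\theta_j|<\delta$ and $|\sigma(H_{ij})-h_j\delta_{ij}|<\delta$ on $\overline U$. By \eqref{eq:crit},
\[
\|D_jv\|^2\succeq 2s(h_j^+-\delta)\|v\|^2 .
\]
The operator $\sum h_j\epsilon_j\iota_j$ acts on the basis form with multi-index $J$ as $\sum_{j\in J}h_j$, and only multi-indices with $|J|<p$ occur in $v$. Hence \eqref{eq:main} gives the lower bound $\big(2s(\nu-C\delta)-C\delta^{-1}\big)\|v\|^2$, with $C$ independent of $\delta$. Fixing $\delta$ small proves \eqref{eq:micro}.

\emph{Step 3: conclusion.} Choose finitely many such $\psi$ with $\sum|\sigma(\psi)|^2=1$. Then $\sum\|\psi u\|^2\succeq\|u\|^2$. Since $[d,\psi]\in\Psi^0$ and $[B,\psi]\in\Psi^{-1}$, we also have $C(\mathcal E_s(u)+\|u\|^2)\succeq\sum\mathcal E_s(\psi u)$. Therefore
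\[
cs\|u\|^2\le C\big(\mathcal E_s(u)+\|u\|^2\big)+C_s\mathcal N(u)\|u\|_{-1}.
\]
By \eqref{eq:N}, the last term is at most $\mathcal E_s(u)+\|u\|^2+C_s\|u\|_{-1}^2$. This proves the estimate for large $s$.

Every operator above is polynomial in $s$. So the constants involve only a fixed number of derivatives of the coefficients of $d$ and of the structure functions of $A$. The inequalities imposed on the sets $\overline U$ are open conditions on the anchor. Thus the same frames, cut-offs and constants work for $d_Q$ when $Q\in\MC$ and $\|Q\|_a$ is small.
\end{proof}

\subsection{The finiteness theorem}\label{sec:finite}

Fix
\[
b=a+2,\qquad r=40(b+4).
\]
A \emph{level} is an even integer $\tau\ge\tau_0$, where $\tau_0>r+a$ is an even integer chosen in Lemma \ref{lem:reg}. At level $\tau$, let $d^\dagger$ be the adjoint of $d$ for $\la-,-\ra_\tau$. On $\Gamma(V^k)$ put
\[
q(u)=\|du\|_\tau^2+\|d^\dagger u\|_\tau^2,\qquad \square_\mu=dd^\dagger+d^\dagger d+\mu^2\Delta\quad(0<\mu\le1).
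\]
The operator $\square_\mu$ has principal symbol $|\rho^*\xi|^2+\mu^2|\xi|^2$, so it is elliptic. It is positive and self-adjoint on $\mathsf W^\tau$. As $\mu\to0$, its eigenvalues decrease to the min-max values $\lambda_1\le\lambda_2\le\cdots$ of $q(u)/\|u\|_\tau^2$ on smooth sections.

From now on, $\lesssim$ denotes an inequality up to a constant that depends on $\tau$ and on an upper bound $K$ for $N_{\tau+b}$, but not on $\mu$ and not otherwise on $Q$. We always assume that $\|Q\|_a$ is as small as Proposition \ref{prop:basic} requires.

\begin{lemma}\label{lem:reg}
If $\tau_0$ is large enough, then for every level $\tau$ and $j=2,4,\dots,r$,
\[
\|u\|_{\tau+j}+\|d^\dagger u\|_{\tau+j}\lesssim\|\square_\mu u\|_{\tau+j}+N_{\tau+j+a}\big(\|u\|_\tau+\|d^\dagger u\|_\tau\big).
\]
\end{lemma}

\begin{proof}
Put $s=\tau-j$, $w=\Lambda^{\tau+j}u$, $y=d^{(s)}w$ and $z=d^{(s)*}w=\Lambda^{\tau+j}d^\dagger u$. We have $\la\square_\mu u,u\ra_{\tau+j}=\la\square_\mu u,\Lambda^{2j}u\ra_\tau$. Dropping the positive term in $\mu$ gives
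\[
\la\square_\mu u,u\ra_{\tau+j}\ge\la d^{(\tau+j)}w,y\ra+\la z,d^{(\tau+j)*}w\ra=\|y\|^2+\|z\|^2+\la Zw,y\ra+\la Zz,w\ra,
\]
where $Z=2jB-R_s+R_{\tau+j}$. Let
\[
\mathcal R=\|u\|_{\tau+j-1}+\|d^\dagger u\|_{\tau+j-1}+N_{\tau+j+a}\big(\|u\|+\|d^\dagger u\|\big).
\]
Lemma \ref{lem:comm} and Proposition \ref{prop:basic} give
\begin{gather*}
\|Zw\|\le C_0\|w\|+O(\mathcal R),\qquad \|Zz\|\le C_0\|z\|+O(\mathcal R),\\
\|w\|\le C_0s^{-1/2}(\|y\|+\|z\|)+O(\mathcal R),
\end{gather*}
with $C_0$ independent of $\tau$ and $K$. For $\tau_0$ large, it follows that
\[
\|w\|^2+\|z\|^2\lesssim\|\square_\mu u\|_{\tau+j}\|w\|+\mathcal R^2 .
\]
The norms of order $\tau+j-1$ in $\mathcal R$ are absorbed by interpolation between $\tau$ and $\tau+j$.
\end{proof}

In particular, there is $\gamma_0=\gamma_0(\tau,K)>0$ such that every eigenfunction $f$ of $\square_\mu$ with eigenvalue below $\gamma_0$ satisfies
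\begin{equation}\label{eq:eigen}
\|f\|_{\tau+j}\lesssim N_{\tau+j+a}\|f\|_\tau,\qquad j=2,4,\dots,r.
\end{equation}

\begin{lemma}[Approximate homotopy]\label{lem:homotopy}
Suppose that $\lambda_{m+1}\ge\gamma$, where $0<\gamma\le\gamma_0$. Let $P$ be the spectral projection of $\square_\mu$ onto the eigenvalues below $\gamma$, so that $P$ has rank at most $m$. There is a linear map $\mathsf h:\Gamma(V^k)\to\Gamma(V^{k-1})$ such that
\begin{align*}
\|\mathsf hf\|_{\tau+j}&\lesssim\|f\|_{\tau+j}+N_{\tau+j+a}\|f\|_\tau\qquad(j=0,2,\dots,r),\\
\|f-d\mathsf hf\|_\tau&\lesssim\|Pf\|_\tau+\|f\|_\tau^{1/2}\|df\|_\tau^{1/2}+\mu^2\|f\|_{\tau+2}.
\end{align*}
Here the constants also depend on $m$ and $\gamma$.
\end{lemma}

\begin{proof}
Put $u=\square_\mu^{-1}(f-Pf)$ and $\mathsf hf=d^\dagger u$. Then $\|u\|_\tau^2+q(u)\lesssim\|f\|_\tau^2$. Lemma \ref{lem:reg} and \eqref{eq:eigen} give the first estimate, and the same bound for $\|u\|_{\tau+j}$.

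Next, $f-d\mathsf hf=d^\dagger du+g$ with $g=Pf+\mu^2\Delta u$. Since $d^2=0$,
\[
\|d^\dagger du\|_\tau^2=\la df,du\ra_\tau-\la g,d^\dagger du\ra_\tau .
\]
Hence $\|d^\dagger du\|_\tau\le(\|df\|_\tau\|du\|_\tau)^{1/2}+\|g\|_\tau$, and the second estimate follows.
\end{proof}

\begin{theorem}[Finiteness]\label{thm:finite}
Let $A$ be a $p$-convex Lie algebroid over a closed manifold. The cohomology $H^k$ of an $A$-complex of depth $e$ is finite dimensional for $k<p-e$. At every level, $\dim H^k$ is the number of vanishing $\lambda_i$.
\end{theorem}

\begin{proof}
Let $Z^s$ be the space of $k$-cocycles of class $\mathsf W^s$, and $Z^\infty$ the space of smooth ones. Fix a level $\tau$. By Proposition \ref{prop:basic}, $\|u\|_\tau^2\lesssim q(u)+\|u\|_{\tau-1}^2$, so only a finite number $m$ of the $\lambda_i$ vanish.

Let $\mu\to0$ along a suitable sequence. By \eqref{eq:eigen}, the first $m$ normalized eigenfunctions of $\square_\mu$ converge weakly in $\mathsf W^{\tau+r}$, hence strongly in $\mathsf W^{\tau+2}$. Their limits span an $m$-dimensional space $\mathcal H_\tau\subset Z^{\tau+r}$, which is $\mathsf W^\tau$-orthogonal to the coboundaries. Let $\Pi_\tau$ be the orthogonal projection onto $\mathcal H_\tau$.

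For $f\in Z^{\tau+j}$, with $j=2,4,\dots,r$, apply Lemma \ref{lem:homotopy} (extended by continuity) to $f-\Pi_\tau f$, and take a weak limit as $\mu\to0$. This gives
\begin{equation}\label{eq:hodge}
f=\Pi_\tau f+dX,\qquad X\in \mathsf W^{\tau+j}.
\end{equation}
Approximating $X$ by smooth sections, we see that $Z^{\tau+4}$ is $\mathsf W^\tau$-dense in $Z^{\tau+2}$. Applying this at all successive levels, with summable errors, we find:
\begin{equation}\label{eq:dense}
Z^\infty\text{ is $\mathsf W^\tau$-dense in }Z^{\tau+2}.
\end{equation}
So $\Pi_\tau:Z^\infty\to\mathcal H_\tau$ is onto, and it kills the coboundaries. After increasing $\tau_0$, we may assume that \eqref{eq:dense} also holds in degree $k-1$.

Suppose that $f\in Z^\infty$ and $\Pi_\tau f=0$. By \eqref{eq:hodge}, $f$ is a $\mathsf W^{\tau+2}$-limit of coboundaries, so $\Pi_{\tau+2}f=0$. Inductively, for every level $s\ge\tau$ we have $f=dX_s$ with $X_s\in \mathsf W^{s+2}$. The difference $X_{s+2}-X_s$ is a cocycle. By \eqref{eq:dense} in degree $k-1$, we can successively add smooth cocycles to the $X_{s+2}$ so that $\|X_{s+2}-X_s\|_s\le2^{-s}$. Then $X_s$ converges to a smooth primitive of $f$. Thus $H^k\cong\mathcal H_\tau$.
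\end{proof}

\subsection{Moduli and rigidity}\label{sec:moduli}

\begin{theorem}\label{thm:moduli}
Let $L$ be a deformation problem of depth $e$ over an $(e+2)$-convex Lie algebroid on a closed manifold. Then $m=\dim H^1(L)$ is finite, and the following hold.
\begin{enumerate}
\item There is a set $\mathcal K\subset\MC$, of Hausdorff dimension at most $m$ in every $C^k$ norm, such that every $Q\in\MC$ sufficiently $C^\infty$-close to $0$ is gauge equivalent to an element of $\mathcal K$.
\item Let $Q_\eta\in\MC$ be a smooth family, defined for $\eta$ near $0\in\R^n$, with $Q_0=0$. Suppose that its first derivatives at $0$ span $H^1(L)$. Then every $Q\in\MC$ sufficiently close to $0$ is gauge equivalent to some $Q_\eta$.
\item If $m=0$, every $Q\in\MC$ sufficiently close to $0$ is gauge equivalent to $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (1), a gauge invariant map $\MC\to\R^{m+1}$ that is Lipschitz for some $C^k$ norm sends a neighborhood of $0$ to a set of measure zero. In this sense there are at most $m$ independent invariants. No assumption is made on obstructions, and $H^2(L)$ may be infinite dimensional.
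\end{remark}

The proof is a Nash--Moser iteration with two special features. First, it acts on sets of structures: each step shrinks a set in all but $m$ directions and then subdivides it. Second, the homotopy $\mathsf h$ only controls $r$ derivatives above its level, so the level has to be raised infinitely often. We begin by showing that the same number $m$ works at all levels and at all nearby points. From now on we work in degree $1$.

\begin{lemma}\label{lem:gap}
There is $0<\delta_0<1$ with the following property. Put $\mathcal U=\{Q\in\MC:\|Q\|_{\tau_0+b}<\delta_0\}$. For every level $\tau$ and every $K$ there is $\gamma>0$ such that $\lambda_{m+1}\ge\gamma$ for all $d_Q$ with $Q\in\mathcal U$ and $N_{\tau+b}(Q)\le K$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_{m+1}<\gamma\le\gamma_0$. For small $\mu$, the first $m+1$ eigenfunctions of $\square_\mu$ span a space $U$ on which $q(f)\le\gamma\|f\|_\tau^2$. By \eqref{eq:eigen}, also $\|f\|_{\tau+2}\lesssim\|f\|_\tau$ on $U$.

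Let $\tau=\tau_0$, where we may take $K=2$. The operator $[Q,-]$ and its $\mathsf W^\tau$-adjoint map $\mathsf W^{\tau+1}$ to $\mathsf W^\tau$ with norm $O(\delta_0)$. So the form $q$ of $d_0$ is at most $(\gamma^{1/2}+C\delta_0)^2\|f\|_\tau^2$ on $U$. For small $\gamma$ and $\delta_0$, this contradicts Theorem \ref{thm:finite}.

Let $\tau>\tau_0$. By induction, Lemma \ref{lem:homotopy} provides $P$ and $\mathsf h$ at level $\tau-2$, with a parameter $\mu$ as small as we like. Choose $f\in U$ with $\|f\|_\tau=1$ and $Pf=0$. Put $X=\mathsf hf$ and $g=f-d_QX$. Then
\[
\|X\|_{\tau+2}+\|g\|_{\tau+1}\lesssim1,\qquad\|g\|_{\tau-2}\lesssim\gamma^{1/4},
\]
so $\|g\|_\tau\lesssim\gamma^{1/12}$. Therefore
\[
1=\la d_Q^\dagger f,X\ra_\tau+\la f,g\ra_\tau\lesssim\gamma^{1/2}+\gamma^{1/12},
\]
which is impossible for small $\gamma$.
\end{proof}

Put $\ell=r+a$. A \emph{$(\tau,\eps)$-cell} is a non-empty set $S\subset\MC$ whose $\mathsf W^\tau$-diameter is at most $\eps$ and for which
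\[
T(S):=\sup_{Q\in S}N_{\tau+\ell}(Q)\le\eps^{-1}.
\]
We denote by $e^X\cdot Q$ the image of $Q$ under the time one gauge flow of $X\in L^0$.

\begin{lemma}[One step]\label{lem:step}
For every level $\tau$ and every $K$ there are $C$ and $\eps(\tau,K)>0$ with the following property. Let $S\subset\mathcal U$ be a $(\tau,\eps)$-cell with $\eps\le\eps(\tau,K)$ and $N_{\tau+b}\le K$ on $S$. To each $Q\in S$ one can assign $X\in L^0$ so that $Q^+=e^X\cdot Q$ satisfies:
\begin{enumerate}
\item $\|X\|_\tau+\|Q^+-Q\|_{\tau+b+2}\le\eps^{9/10}$ and $\|Q^+-Q\|_{\tau-1}\le C\eps$;
\item $N_s(Q^+)\le C\big(N_s(Q)+\eps^{-1/12}T(S)\big)$ for $s=\tau+\ell$ and $s=\tau+\ell+2$;
\item $S$ has a partition into at most $C\eps^{-m/3}$ subsets whose images under $Q\mapsto Q^+$ are $(\tau,\eps^{4/3})$-cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a center $Q_*\in S$ and put $d=d_{Q_*}$. Lemmas \ref{lem:gap} and \ref{lem:homotopy}, with $\mu=\eps$, provide $P$ and $\mathsf h$. Let $\mathsf S_t$ be the spectral projection of $\Lambda$ onto the eigenvalues at most $t$. For $Q\in S$ put
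\[
\beta=Q-Q_*,\qquad t=\eps^{-3/r},\qquad X=\mathsf S_t\mathsf h\beta .
\]
We have $\|\mathsf h\beta\|_\tau\lesssim\eps$ and $\|\mathsf h\beta\|_{\tau+r}\lesssim T(S)\le\eps^{-1}$. Since $r=40(b+4)$, interpolation gives
\[
\|\beta\|_{\tau+b+4}+\|X\|_{\tau+b+4}\lesssim\eps^{19/20},\qquad N_{\tau+b+4}(Q)\lesssim\eps^{-1/40}.
\]
Now (1) follows from Lemma \ref{lem:flow}. So does (2), because
\[
\|X\|_{\tau+\ell+3}\lesssim t^{a+3}T(S)\le\eps^{-1/12}T(S).
\]
In particular, $N_{\tau+\ell}(Q^+)\le\eps^{-4/3}$ for small $\eps$.

For (3), write
\[
Q^+-Q_*=(\beta-d\mathsf h\beta)+d(1-\mathsf S_t)\mathsf h\beta-[\beta,X]+(Q^+-Q+d_QX).
\]
In $\mathsf W^\tau$, the second term is $O(t^{1-r}\eps^{-1})$, and the last two are $O(\eps^{9/5})$ by Lemma \ref{lem:flow}. So these three terms are $O(\eps^{7/5})$. The Maurer--Cartan equation gives $d\beta=-\frac12[\beta,\beta]=O(\eps^{9/5})$. Applying Lemma \ref{lem:homotopy} to $f=Q-Q'$, for $Q,Q'\in S$, we obtain
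\[
\|Q^+-Q'^+\|_\tau\lesssim\|P(Q-Q')\|_\tau+\eps^{7/5}.
\]
The set $P(S)$ has diameter at most $\eps$ in a Euclidean space of dimension at most $m$. Cut it into $O(\eps^{-m/3})$ pieces whose diameter is a small multiple of $\eps^{4/3}$. Their preimages give the required partition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
The number $m$ is finite by Theorem \ref{thm:finite}. We may assume that all the thresholds $\eps(\tau,K)$ are smaller than a small absolute constant. Call a $(\tau,\eps)$-cell $S$ \emph{admissible} if $\|Q\|_{\tau_0+b}+\eps^{1/2}<\delta_0$ on $S$, and if $\eps\le\eps(\tau,K+1)$ for some upper bound $K$ of $N_{\tau+b}$ on $S$. For small $\eps$, the neighborhood
\[
S_0=\{Q\in\MC:\|Q\|_{\tau_0+\ell}<\eps/2\}
\]
is an admissible $(\tau_0,\eps)$-cell.

\emph{Step 1: iteration at a fixed level.} Let $S$ be an admissible $(\tau,\eps)$-cell, and put $\eps_j=\eps^{(4/3)^j}$. Apply Lemma \ref{lem:step} to $S$, then to each resulting cell, and so on. This is legitimate because, by part (1) of that lemma, each point moves in total by at most $\eps^{1/2}/2$ in $\mathsf W^{\tau+b+2}$.

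Let $Q_j$ be the position of $Q\in S$ after $j$ steps. Since $\prod_{i<j}\eps_i^{-1/3}\le\eps_j^{-1}$, parts (2) and (3) show that the points $Q_j$ lie in at most $C^j\eps_j^{-m}$ $(\tau,\eps_j)$-cells, and that
\begin{equation}\label{eq:growth}
N_s(Q_j)\le C^j\big(N_s(Q)+\eps^{-1}\eps_j^{-1/4}\big),\qquad s=\tau+\ell,\ \tau+\ell+2 .
\end{equation}
Here $C$ depends only on $S$.

\emph{Step 2: raising the level.} Fix a large integer $j_0$. Stop each $Q\in S$ at the first step $j\ge\max(j_0,N_{\tau+\ell+2}(Q))$. Group together the points that stop at the same step $j$ and in the same $(\tau,\eps_j)$-cell. If $j_0$ is large, each group is a $(\tau+2,\eps_j^{9/10})$-cell. Indeed, \eqref{eq:growth} gives $N_{\tau+\ell+2}(Q_j)\le\eps_j^{-9/10}$, and interpolation bounds the $\mathsf W^{\tau+2}$-diameter by $2\eps_j^{1-4/\ell}$.

On these new cells $N_{\tau+2+b}\le\eps^{-1}+1$, and this bound does not depend on $j_0$. Hence they are admissible for $j_0$ large. We have thus moved $S$ into countably many admissible cells of level $\tau+2$.

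\emph{Step 3: convergence.} Start from $S_0$ and repeat Steps 1 and 2 indefinitely. Each $Q\in S_0$ undergoes the flows of a sequence $X_1,X_2,\dots$, at levels tending to infinity. The parameter $\eps$ of each step is at most the $\frac65$-th power of the previous one, even when the level changes, because $\frac43\cdot\frac9{10}=\frac65$. By Lemma \ref{lem:step}(1), every Sobolev norm of $X_i$ therefore tends to zero faster than any exponential in $i$.

Run the flow of $X_i$ during a time interval of length $2^{-i}$, reparametrized by a bump function. This gives a smooth path in $L^0$ on $[0,1]$. Consequently, the iterates of $Q$ converge in $C^\infty$ to an element $Q_\infty\in\MC$ that is gauge equivalent to $Q$. Put $\mathcal K=\{Q_\infty:Q\in S_0\}$.

\emph{Step 4: dimension.} Return to an admissible cell $S$ of level $\tau$, and consider a point that stops at step $j$. By Lemma \ref{lem:step}(1),
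\[
\|Q_\infty-Q_{j-1}\|_{\tau-1}\le C\eps_{j-1}+2\big(\eps_{j-1}^{6/5}\big)^{9/10}\le C'\eps_{j-1}.
\]
The limits of all such points are thus covered by $C^j\eps_{j-1}^{-m}$ sets of $\mathsf W^{\tau-1}$-diameter at most $C''\eps_{j-1}$. The sum of the $(m+1/\tau)$-th powers of these diameters, over all $j\ge j_0$, is
\[
O\Big(\sum_{j\ge j_0}C^j\eps_{j-1}^{1/\tau}\Big).
\]
It tends to zero as $j_0\to\infty$, whatever choices are made at the higher levels.

There are countably many admissible cells at level $\tau$. We choose their integers $j_0$ so that these sums add up to at most $2^{-\tau}$. For $s<\tau$ and $\sigma>1/\tau$, the $(m+\sigma)$-dimensional Hausdorff content of $\mathcal K$ in $\mathsf W^s$ is then at most $2^{-\tau}$. Letting $\tau\to\infty$ and using the Sobolev embedding proves (1).

\emph{Step 5: completeness.} Restrict $\eta$ to a small closed ball. Let $\kappa_\eta:\R^n\to L^1$ be the derivative of the family at $\eta$. Its image consists of $d_{Q_\eta}$-cocycles. Replace $d_{Q_\eta}:L^0\to L^1$ by
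\[
L^0\oplus\R^n\to L^1,\qquad (X,v)\mapsto d_{Q_\eta}X+\kappa_\eta v .
\]
This adds to $\square_\mu$ the operator $\kappa_\eta\kappa_\eta^\dagger$, which is uniformly bounded from $\mathsf W^\tau$ to $\mathsf W^{\tau+r}$. So Lemmas \ref{lem:reg} and \ref{lem:homotopy} remain true for the enlarged complex.

For this complex, $\lambda_1>0$ at $\eta=0$. Otherwise, as in the proof of Theorem \ref{thm:finite}, the first eigenfunctions would converge to a non-zero element of $Z^{\tau+r}$ orthogonal to the coboundaries and to the image of $\kappa_0$. It would then be orthogonal to all of $Z^\infty$, contradicting \eqref{eq:dense}. Hence the proof of Lemma \ref{lem:gap} applies to the enlarged complexes with $0$ in place of $m$.

Now carry out the proof of Lemma \ref{lem:step} for a cell $\{Q,Q_\eta\}$ with center $Q_\eta$. This time $P=0$ and $\mathsf h(Q-Q_\eta)=(X',v)$, with $|v|\lesssim\eps$. Replace $Q$ by $e^{\mathsf S_tX'}\cdot Q$, and $Q_\eta$ by $Q_{\eta+v}$. In every norm, $Q_{\eta+v}=Q_\eta+\kappa_\eta v+O(\eps^2)$. So estimates (1) and (2) of the lemma hold for both points, and the new pair is a $(\tau,\eps^{4/3})$-cell without any subdivision.

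Apply Steps 1--3 to the pair $\{Q,0\}$, always stopping its two points at a common step. The increments $v$ have a small sum, so $\eta$ stays in the ball and converges. The two points have the same limit, which proves (2). Statement (3) is the case $n=0$.
\end{proof}

\subsection{VB-groupoids}\label{sec:groupoids}

Let $(\mathcal V\rightrightarrows E;\mathcal G\rightrightarrows M)$ be a VB-groupoid, with VB-algebroid $(W\Rightarrow E;A\Rightarrow M)$. If $\mathcal G$ has $n$-connected source fibers, the linear van Est map $H^k_{\dl}(\mathcal V)\to H^k_{\dl}(W)$ is an isomorphism for $k<n$ \cite[Theorem 1.5.3]{LV2}.

\begin{corollary}
Suppose that $A$ is $p$-convex and that $\mathcal G$ has $(p-1)$-connected source fibers.
\begin{enumerate}
\item $H^k_{\dl}(\mathcal V)$ is finite dimensional for $k\le p-2$.
\item Let $p\ge3$. There is a set $\mathcal K$ of VB-algebroid structures on $W$, of Hausdorff dimension at most $\dim H^1_{\dl}(\mathcal V)$, with the following property. If $(\mathcal V_\epsilon)$ is a deformation of $\mathcal V$ over $M\times I$ with $1$-connected source fibers, then $\mathcal V_\epsilon$ integrates a member of $\mathcal K$ for small $\epsilon$. If $H^1_{\dl}(\mathcal V)=0$, then $\mathcal V_\epsilon\cong\mathcal V$ for small $\epsilon$.
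\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) follows from Theorem \ref{thm:finite} and Example \ref{ex:VB}. For (2), the VB-algebroid of the deformation is a double vector bundle over $M\times I$. A splitting and parallel transport identify it with $W\times I$. We obtain a smooth path in $\MC$, to which Theorem \ref{thm:moduli} applies. Finally, isomorphisms of VB-algebroids integrate to isomorphisms of source $1$-connected VB-groupoids \cite{BCH}.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Actions of simple Lie groups and of their lattices}

Let $G$ be a connected non-compact simple Lie group with finite center, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and maximal compact subgroup $K$. The \emph{index} $i(G)$ is the least codimension of a proper Lie triple system in $\mathfrak p$. It is at least the real rank of $G$, and it equals $1$ only if $G$ is locally isomorphic to $SO(n,1)$ \cite[Theorems 1.1 and 1.2]{BO}.

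We consider closed $G$-manifolds $M$ with the following property.
\begin{enumerate}
\item[$(*)$] There are a finite dimensional $G$-module $U$ and an equivariant map $J:T^*M\to U$, linear and injective on each fiber, whose image contains no non-zero $G$-fixed vector.
\end{enumerate}

\begin{example}\label{ex:projective}
Let $V$ be a finite dimensional $G$-module without non-zero fixed vectors. Then $\mathbb P(V)$ satisfies $(*)$, through the inclusions $T^*_l\mathbb P(V)=\operatorname{Hom}(V/l,l)\subset\operatorname{End}V$. Indeed, the image of a non-zero fixed element would be an invariant line, and $G$ acts trivially on such a line.

If $V$ is irreducible, all its Grassmannians and flag manifolds satisfy $(*)$: their covectors are nilpotent endomorphisms, and Schur's lemma applies. Compact homogeneous spaces of $G$ satisfy $(*)$ with $U=\mathfrak g^*$. Finally, $(*)$ is preserved by finite products, with the diagonal action.
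\end{example}

Let $\Gamma\subset G$ be a torsion-free cocompact lattice. The \emph{suspension} of its action on $M$ is the flat bundle $\Gamma\backslash(G/K\times M)\to\Gamma\backslash G/K$.

\begin{proposition}\label{prop:KN}
If $M$ satisfies $(*)$, then the action algebroid $\mathfrak g\ltimes M$ and the horizontal foliation of the suspension are $i(G)$-convex.
\end{proposition}

\begin{proof}
We use the convexity of the length function found by Kempf and Ness \cite{KN}. Choose an inner product on $U$ for which $\mathfrak k$ acts by skew-symmetric operators and $\mathfrak p$ by symmetric ones. Define a metric on $M$ by $|\xi|=|J\xi|$.

Let $u=J\xi$ have length one, and let $Y\in\mathfrak p$. The first two derivatives of $\log|e^{tY}u|$ at $t=0$ are $\la Yu,u\ra$ and $2|Yu|^2-2\la Yu,u\ra^2$. At a critical $\xi$ we therefore have
\[
\operatorname{Hess}_\xi(Y,Y)=2|Yu|^2 .
\]
This is positive on any complement of the Lie triple system $\mathfrak p_u=\{Y\in\mathfrak p:Yu=0\}$. Since $\mathfrak p$ generates $\mathfrak g$ and $u$ is not fixed, $\mathfrak p_u\ne\mathfrak p$. So $\mathfrak p_u$ has codimension at least $i(G)$.

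For the suspension, declare the horizontal and vertical directions orthogonal, and give the fiber over $gK$ the metric $|g^{-1}J\xi|$. This is well defined and $\Gamma$-invariant. Along a leaf, $\varphi$ is the function $gK\mapsto\log|g^{-1}u|$. The same computation, along the geodesics $ge^{tY}K$, applies at its critical points.
\end{proof}

\begin{theorem}\label{thm:actions}
Suppose that $G$ is not locally isomorphic to $SO(n,1)$ and that $M$ satisfies $(*)$, for instance as in Example \ref{ex:projective}.
\begin{enumerate}
\item The spaces $H^1(\mathfrak g,\mathfrak X(M))$ and $H^1(\Gamma,\mathfrak X(M))$ are finite dimensional.
\item Every action of $\mathfrak g$ (resp.\ $\Gamma$) sufficiently $C^\infty$-close to the given one is smoothly conjugate to a member of a set of actions whose Hausdorff dimension is at most the dimension of the corresponding $H^1$. If that space vanishes, the action is locally rigid.
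\item If $i(G)\ge3$, Theorem \ref{thm:moduli} applies to every VB-algebroid over $\mathfrak g\ltimes M$. In particular, it applies to every $G$-vector bundle over $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:moduli} and Proposition \ref{prop:KN} to Examples \ref{ex:actions} and \ref{ex:VB}. For $\Gamma$ we use the standard dictionary between actions and flat connections. Since $G/K$ is contractible, the complex of the suspension computes $H(\Gamma,\mathfrak X(M))$. An action close to the given one on a finite generating set is the holonomy of a flat connection close to the given one. Finally, holonomy is Lipschitz from $C^{k+1}$-bounded sets of connections to actions with the $C^k$ distance, so it does not increase Hausdorff dimension.
\end{proof}

Some hypothesis such as $(*)$ is needed. By inducing arbitrary flows from a parabolic subgroup, one obtains very flexible actions of every such $G$ (see Stuck's construction in \cite{Fi2}).

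\subsection{Logarithmic tangent bundles}

Let $Z_1,\dots,Z_n\subset M$ be closed embedded hypersurfaces with normal crossings. Let $A$ be the Lie algebroid of vector fields tangent to all of them.

\begin{proposition}
The Lie algebroid $A$ is $p$-convex for all $p$. Hence every VB-algebroid over $A$ has finite dimensional linear deformation cohomology and satisfies Theorem \ref{thm:moduli}. Moreover, every Lie algebroid structure close to $A$ is isomorphic to $A$.
\end{proposition}

\begin{proof}
A covector $\xi\in\Sigma$ is a combination of the differentials of local equations $x_i$ of the hypersurfaces through its base point. For $\alpha=\sum x_i\partial_{x_i}$ we have $\widehat\alpha\varphi(\xi)=-1$. So there are no critical covectors.

It remains to show that $C_{\mathrm{def}}(A)$ is acyclic. Taking the normal components of the symbol gives a surjective cochain map
\[
C_{\mathrm{def}}(A)\to\bigoplus_i\Omega(A|_{Z_i},NZ_i).
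\]
View an element of the kernel as a vector field on $A[1]$. Its symbol lifts uniquely to $A$, so it has a unique expression $\iota_\omega+[d_A,\iota_{\omega'}]$, with $\omega$ and $\omega'$ forms with values in $A$. It is closed only if $\omega=0$, and then it is exact. The target is acyclic by Cartan's formula, because the canonical section $x_i\partial_{x_i}$ of $A|_{Z_i}$ is central and acts on $NZ_i$ as $-1$.
\end{proof}

\subsection{Optimality of the range}

Let $\mathcal O$ be the ring of integers of a totally real number field of degree $p+1$, with $p\ge1$. By Dirichlet's theorem, the logarithms of the totally positive units form a lattice $\mathbb Z^p$ in the hyperplane $\mathfrak a=\{t\in\R^{p+1}:\sum t_i=0\}$. These units act on the torus $\R^{p+1}/\mathcal O$. Let $A$ be the horizontal foliation of the suspension $(\mathfrak a\times\R^{p+1}/\mathcal O)/\mathbb Z^p$. The cohomology of such actions was studied by A.~Katok and S.~Katok \cite{KK}.

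\begin{proposition}
The Lie algebroid $A$ is $p$-convex, and $H^p(A)$ is infinite dimensional. For $p=2$, there is a VB-algebroid $W$ over $A$ such that $H^1_{\dl}(W)$ is infinite dimensional.
\end{proposition}

\begin{proof}
For the natural metric, $\varphi=\frac12\log\sum e^{2t_i}\xi_i^2$ along a leaf. At a critical point all $p+1$ summands are equal. The Hessian is then a positive multiple of the Euclidean form on $\mathfrak a$, so $A$ is $p$-convex. The rational points of the torus give infinitely many compact leaves. Integration over them gives linearly independent functionals on $H^p(A)$.

For the last claim, take the split VB-algebroid whose side bundle and core are trivial line bundles, with trivial representations, zero core-anchor and zero curvature. Then $\Omega(A)[1]$ is a direct summand of $C_{\dl}(W)$, so $H^2(A)\subset H^1_{\dl}(W)$.
\end{proof}

\appendix
\section{}\label{sec:app}

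We recall two estimates used in Section \ref{sec:theory}. Both follow from the Leibniz rule and interpolation; see \cite[Chapters 13 and 16]{Ta} for the underlying inequalities.

\begin{alemma}\label{lem:comm}
For even $s\ge2$ and $l=0,1$, the remainder in \eqref{eq:ds} satisfies
\[
\|R_s\Lambda^su\|_l\le C_s\big(N_a\|u\|_{s+l-1}+N_{s+a}\|u\|\big).
\]
In particular, $R_s$ and $R_s^*$ map $\mathsf W^{-1}$ to $L^2$ with norm at most $C_sN_{s+a}$.
\end{alemma}

\begin{proof}
Put $s=2n$. Then
\[
\Delta^nd=\sum_j\binom nj\operatorname{ad}_\Delta^j(d)\,\Delta^{n-j},
\]
and $R_s\Lambda^s$ is the sum of the terms with $j\ge2$. Since $\Delta$ has scalar principal symbol, $\operatorname{ad}^j_\Delta(d)$ has order at most $j+1$. So $R_s\Lambda^s$ is a differential operator of order at most $s-1$. Each of its terms distributes at most $s+1$ derivatives between $u$ and a coefficient of $d$. Therefore
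\[
\|R_s\Lambda^su\|_l\le C_s\sum_{i=0}^{s+l-1}N_{a+i}\|u\|_{s+l-1-i},
\]
and interpolation bounds every term by the two extreme ones. The claim on $R_s^*$ is dual to the case $l=1$.
\end{proof}

\begin{alemma}\label{lem:flow}
Let $s\ge a$. Then $\|[u,v]\|_s\le C_s\|u\|_{s+1}\|v\|_{s+1}$. Let $Q\in\MC$ and $X\in L^0$ satisfy $\|Q\|_a\le1$ and $\|X\|_{a+1}\le1$. Then the gauge flow $Q_\sigma$ of $X$ starting at $Q$ exists for $\sigma\in[0,1]$, stays in $\MC$, and satisfies
\begin{align*}
\|Q_\sigma\|_s&\le C_s\big(\|Q\|_s+\|X\|_{s+1}\big),\\
\|Q_\sigma-Q\|_s&\le C_s\|X\|_{s+1}\sup\nolimits_\sigma N_{s+1}(Q_\sigma),\\
\|Q_1-Q+d_QX\|_s&\le C_s\|X\|_{s+1}\sup\nolimits_\sigma\|Q_\sigma-Q\|_{s+1}.
\end{align*}
\end{alemma}

\begin{proof}
The bracket estimate holds because $\mathsf W^s$ is an algebra. Since $[X,-]$ is a derivation of the vector bundle $V$, the equation $\dot Q_\sigma=[X,Q_\sigma]-d_0X$ is a linear transport equation, so it has a global smooth solution. The curvature $d_0Q_\sigma+\frac12[Q_\sigma,Q_\sigma]$ solves the associated homogeneous equation, and hence remains zero.

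Integration by parts and Moser's commutator inequality give
\[
\tfrac{d}{d\sigma}\|Q_\sigma\|_s\le C_s\big(\|X\|_a\|Q_\sigma\|_s+\|X\|_{s+1}N_a(Q_\sigma)\big).
\]
Gronwall's lemma, applied first with $s=a$, gives the first inequality. The second follows by integrating the equation. The third follows from
\[
Q_1-Q+d_QX=\int_0^1[X,Q_\sigma-Q]\,d\sigma.\qedhere
\]
\end{proof}

\end{document}
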